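\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{asmp}[thm]{Assumption}
\numberwithin{equation}{section}
\newcommand{\A}{\mathbb A}\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}\newcommand{\T}{\mathbb T}\newcommand{\V}{\mathbb V}
\newcommand{\cA}{\mathcal A}\newcommand{\cF}{\mathcal F}\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}\newcommand{\cO}{\mathcal O}\newcommand{\cW}{\mathcal W}
\newcommand{\sH}{\mathsf H}\newcommand{\sJ}{\mathsf J}\newcommand{\m}{\mathfrak m}
\newcommand{\U}{\mathrm U}\newcommand{\GL}{\mathrm{GL}}\newcommand{\vol}{\mathrm{vol}}
\newcommand{\HT}{\pi_{\mathrm{HT}}}\newcommand{\wt}{\widetilde}

\begin{document}
\title{Heights of diagonal cycles for $\U(2)\times\U(3)$ in arbitrary weight and level}
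\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the $p$-adic arithmetic Gan--Gross--Prasad conjecture for $\U(2)\times\U(3)$, in its nonvanishing form, at totally split ordinary primes. The diagonal cycle on the product of a Shimura curve and a compact Picard modular surface has nonzero $p$-adic height if and only if the $p$-adic Rankin--Selberg $L$-function has a simple zero. All interlacing weights are allowed, and neither the CM extension nor the representation is restricted at places away from $p$. The new ingredient is a vanishing theorem for local heights at bad places, proved using the Hodge--Tate period map.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Level and weight in Gross--Zagier formulas}
The formula of Gross and Zagier \cite{GZ} was extended to higher weights by S.~Zhang \cite{Zha97} and to all levels by Yuan, S.~Zhang and W.~Zhang \cite{YZZ}. Qiu \cite{Qiu} treated both aspects at once, using an arithmetic relative trace formula. The $p$-adic theory developed in the same way \cite{PR,Nek95,Dis}.

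These results are the case $n=1$ of the arithmetic Gan--Gross--Prasad conjecture for $\U(n)\times\U(n+1)$ over a CM extension $E/F$ \cite{GGP}. For $n>1$, Disegni and W.~Zhang \cite{DZ} proved a $p$-adic formula in minimal weight under local hypotheses. Among other things, they require that $E/F$ be everywhere unramified, that one of the two representations be unramified at each split place, and that both have conductor at most $1$ at each inert place. We remove the restrictions on weight and tame level when $n=2$.

\begin{table}[h]
\caption{$p$-adic Gross--Zagier theorems}
\begin{tabular}{|l|c|c|}\hline
& Restricted level & Any weight and tame level\\ \hline
$\U(1)\times\U(2)$ & Perrin-Riou, Nekov\'a\v r & Disegni\\ \hline
$\U(2)\times\U(3)$ & Disegni and W.~Zhang & This paper\\ \hline
\end{tabular}
\end{table}

\subsection{Results}
Let $E/F$ be a CM extension with $F\ne\Q$. For $n=2,3$, let $\Pi_n$ be a regular algebraic, conjugate self-dual, cuspidal automorphic representation of $\GL_n(\A_E)$. Put $\Pi=\Pi_2\boxtimes\Pi_3$. Its weight is the irreducible representation $W$ of the compact group $(\U(2)\times\U(3))^{[F:\Q]}$ with base change $\Pi_\infty$.

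\begin{asmp}\label{asmp}
(1) The weights interlace, i.e.\ $W$ has a nonzero vector fixed by the diagonal $\U(2)^{[F:\Q]}$.

(2) The root number of $L(s,\Pi)=L(s,\Pi_2\times\Pi_3)$ is $-1$.

(3) The prime $p$ is odd and totally split in $E$, and $\Pi$ is unramified and ordinary above $p$.
\end{asmp}

Under (1) and (2), the diagonal cycle gives a class $z_\Pi\in H^1_f(E,V_\Pi)$, where $V_\Pi$ is the six-dimensional Rankin--Selberg Galois representation. There is a similar class $\wt z_\Pi$ for the contragredient. Under (3), we have the cyclotomic $p$-adic height $h$ and the cyclotomic $p$-adic $L$-function. The latter vanishes at the trivial character, and we write $\cL_p'(\Pi)$ for its derivative there.

\begin{thm}\label{main}
Under Assumption \ref{asmp}, we have
$$h(z_\Pi,\wt z_\Pi)\ne0\iff \cL'_p(\Pi)\neq0 .$$
\end{thm}

This gives a case of the $p$-adic Beilinson--Bloch--Kato conjecture.

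\begin{cor}
If the $p$-adic $L$-function of $\Pi$ has a simple zero at the trivial character, then $H^1_f(E,V_\Pi)$ contains the nonzero class $z_\Pi$ coming from the diagonal cycle.
\end{cor}

The main work is the following local result. It applies equally to ramified and dyadic places, and to Steinberg and supercuspidal components.

\begin{thm}[Theorem \ref{local}]\label{localintro}
Let $v$ be a finite place of $F$ that is nonsplit in $E$. Consider two Hecke translates of the diagonal cycle whose relative position at $v$ is regular semisimple. After applying a Hecke operator that is nonzero on $\Pi$, their local height at $v$ is zero.
\end{thm}

\subsection{Debts to earlier works}
We follow the relative trace formula approach of W.~Zhang \cite{Zha12}, whose $p$-adic version is due to Disegni and W.~Zhang \cite{DZ}. From Qiu \cite{Qiu}, who builds on \cite{YZZ}, we take the idea of imposing regular support at every bad place and then showing that these places contribute nothing to the given representation. At split places we use the norm argument of Perrin-Riou \cite{PR}. The filtration in \S\ref{igusa} is of the kind used by Boyer \cite{Boy}, Boxer and Pilloni \cite{BP}, and Hamann and Lee \cite{HL}.

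\subsection{Bad places}
For $n=1$, the cycles at a nonsplit place lie over the supersingular locus, and regular models exist at every level. For $n=2$, the cycle passes through the ordinary locus, and suitable regular models are not known at deep level.

We work on the analytic generic fiber. Regularity makes the Hodge--Tate periods of the two cycles disjoint. So the local height factors through the cohomology of a Hecke stable neighborhood of one cycle. On the basic locus, the functional defined by this cycle vanishes by the local Gan--Gross--Prasad conjecture. On the remaining locus, it would force a Frobenius weight $0$ or $2$ on an Igusa threefold. We show that the $\Pi$-part has weights at least $3$.

\subsection{Limitations}
We do not evaluate the constant relating the two sides of Theorem \ref{main}, and our splitting hypothesis on $p$ is stronger than that of \cite{DZ}. The weight bound is proved only for hermitian spaces of dimension at most $3$, which is why we take $n=2$. We do not prove the conjecture for complex $L$-functions. That also requires an archimedean comparison, on which see \cite{Qiu26}.

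\subsection{Organization}
In \S\ref{s2}, we define the cycles, heights and $L$-functions. In \S\ref{s3}, we deduce Theorem \ref{main} from Theorem \ref{localintro}. In \S\ref{s4}, we prove the latter.

\subsection{Notation}
Fix $\mathbb C\simeq\overline\Q_p$. Absolute values of eigenvalues are taken in $\mathbb C$. Coefficients lie in a sufficiently large finite extension $L/\Q_p$ with ring of integers $\cO$. We write $\A$ for the adeles of $F$, a tilde for contragredients, and $f^\vee(g)=f(g^{-1})$. ``Regular'' means regular semisimple.

\section{Diagonal cycles and $p$-adic heights}\label{s2}

\subsection{Shimura varieties and Hecke operators}\label{sh}
At a place $v$ of $F$, consider the pairs of hermitian spaces $\V_{2,v}\subset\V_{3,v}=\V_{2,v}\oplus E_ve$ with $(e,e)=1$. Put
$$H_v=\U(\V_{2,v})\subset G_v=\U(\V_{2,v})\times\U(\V_{3,v}).$$
The representation $\Pi_v$ is tempered \cite{Car}. We use the local Gan--Gross--Prasad conjecture \cite{Beu1} in the following form.

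\begin{itemize}
\item[(A1)] Among all such pairs, and all representations $\pi_v$ of $G_v$ with base change $\Pi_v$, exactly one has a nonzero $H_v$-invariant functional. This functional is unique up to a scalar.
\end{itemize}

From now on $\V_{n,v}$ and $\pi_v$ are these choices, and $G,H,\pi$ are the restricted products over the finite places. By Assumption \ref{asmp}, the spaces $\V_n$ are totally definite and incoherent \cite[\S27]{GGP}. For a finite nonsplit $v$, changing the pair at $v$ gives a totally definite pair over $F$. Denote its groups by $H^{(v)}\subset G^{(v)}$.

Let $X_n$ be the tower of Shimura varieties over $E$ attached to $\V_n$. It is projective of dimension $n-1$. For a neat product level $K\subset G$, let $X=X_K$ be the threefold $(X_2\times X_3)/K$. Let $Y=X_2$, mapped diagonally. The action of $K_p$ on $W$ defines a local system $\cW$ on $X$, and we fix a lattice in it. After a finite extension of $E$, these varieties are unions of components of PEL moduli spaces \cite{RSZ}, and $\cW$ is a weight $0$ summand of the twisted cohomology of an abelian scheme.

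Let $S$ be the set of places of $F$ above a finite set of primes containing $2$ and $p$, such that all data are unramified outside $S$. There we take $K_v$ to be the stabilizer of compatible self-dual lattices.

Let $\T$ be the spherical Hecke algebra over $L$ at the split places outside $S$. Let $\m$ be the kernel of its character $T\mapsto\pi(T)$. We let $\T$ act by pushforward on objects with coefficients in $\cW$, and by the transposed correspondences on objects with coefficients in $\wt\cW$. A subscript $\m$ denotes the generalized eigenspace. We use the same notation for each factor.

The next two facts follow from \cite{Rog,Rog92,BR,Car}. The split places suffice to determine the base change by \cite{Ram}.

\begin{itemize}
\item[(A2)] The group $H^i(X_{n,\overline E},\cW_n)_\m$ vanishes for $i\ne n-1$. For $i=n-1$, its Galois constituents are those of the representation attached to $\Pi_n$, with the appropriate convention on duals. That representation is pure at all finite places.
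\item[(A3)] The $\m$-part of the space of $W$-valued automorphic forms on $G^{(v)}$ is a sum of representations with base change $\wt\Pi$. In particular they are tempered.
\end{itemize}

Put $V=H^3(X_{\overline E},\cW(2))_\m$. Fix $T_0\in\T-\m$ that maps the cohomology of $\cW$ and $\wt\cW$ on $X_{\overline E}$ into its $\m$-part. Replacing $T_0$ by a power, we may assume the same for absolute cohomology, by the Leray spectral sequence.

\subsection{Diagonal cycles}
Fix nonzero $H_p$-invariant vectors $w\in W$ and $\wt w\in\wt W$. For $g\in G$, put $K_g=H\cap gKg^{-1}$. Translation by $g$ gives a finite map $Y_{K_g}\to X$, and $g_p^{-1}w$ is a section of the pullback of $\cW$. For $f\in C_c(G/K)$, define
$$Z(f)=\sum_{g\in G/K}f(g)\,\vol(K_g)\,(Y_{K_g},\,g_p^{-1}w).$$
Define $\wt Z(f)$ in the same way with $\wt w$. Then $TZ(f)=Z(f*T)$ and $T\wt Z(f)=\wt Z(f*T^\vee)$.

By (A2), the $\m$-part of the class of $Z(f)$ in $H^4(X,\cW(2))$ lies in $H^1(E,V)$. As the level at $S$ varies, it is left $H$-invariant and right equivariant in $f$. So (A1) shows that it equals
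$$(\lambda\circ\pi(f))\otimes z_\Pi .$$
Here $\lambda$ is the invariant functional on $\pi$, the space $V_\Pi$ is the multiplicity space of $\wt\pi$ in $V$, and $z_\Pi\in H^1(E,V_\Pi)$. This defines $z_\Pi$ up to a nonzero scalar. We define $\wt z_\Pi$ similarly.

\subsection{Height pairing}\label{ht}
Let $k$ be a finite extension of a nonarchimedean completion $E_u$.

If $u\nmid p$, then $H^*(k,V)=0$ by purity, and we put $V^+=0$.

If $u\mid p$, then $V$ is de Rham, and its constituents are crystalline characters of odd Frobenius weight. It is therefore ordinary. Let $V^+$ be the subrepresentation with the positive Hodge--Tate weights, where $L(1)$ has weight $1$. Cycle classes lie in $H^1_g(k,V)$ \cite{NN}, which here equals
$$H^1_f(k,V)=\ker\big(H^1(k,V)\to H^1(k,V/V^+)\big).$$

We recall the local description of Nekov\'a\v r's height for the ordinary splitting \cite{Nek93}. Let $Z_1,Z_2$ be cycles on $X_k$ with coefficients in $\cW,\wt\cW$, with disjoint supports, and in the image of $T_0$. The cohomology of $X_{\overline k}-|Z_1|$ relative to $|Z_2|$ gives a mixed extension with graded pieces
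$$L(1),\qquad H^3=H^3(X_{\overline k},\cW(2)),\qquad L .$$
The class of $Z_1$ vanishes in $H^1(k,H^3/V^+)$, and the class of $Z_2$ vanishes in $H^1(k,(V^+)^*(1))$. Splitting these two extensions produces a subquotient
$$\kappa_k(Z_1,Z_2)\in H^1(k,L(1))=\widehat{k^\times}\otimes L .$$
It is independent of the splittings, and takes traces in $Z_2$ to norms. For $u\nmid p$, we have, up to a universal sign,
\begin{equation}\label{eta}
\kappa_k(Z_1,Z_2)=\int_{Z_2}\eta
\end{equation}
for any $\eta\in H^3(X_k-|Z_1|,\cW(2))$ with residue $Z_1$.

Let $\log_u:E_u^\times\to\Z_p$ be the local components of the logarithm of the cyclotomic character. For cycles over $E$,
$$h(Z_1,Z_2)=\sum_u h_u(Z_1,Z_2),\qquad h_u=\log_u\circ\,\kappa_{E_u}.$$

\begin{thm}\label{local}
Let $v\in S$ be nonsplit, and let $g\in G_v$ be such that $K_vg$ consists of regular elements. There is $T_v\in\T-\m$ such that, for all right $K^v$-invariant test functions $f_1^v,f_2^v$ on $G^v$,
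$$\kappa_{E_v}\big(T_0Z(1_{K_v}\otimes f_1^v),\ T_vT_0\wt Z(1_{g^{-1}K_v}\otimes f_2^v)\big)=0 .$$
\end{thm}

This theorem is proved in \S\ref{s4}.

\subsection{The $p$-adic $L$-function}\label{Lp}
Choose a place of $E$ above each $v\mid p$, so that $G_v=\GL_2(\Q_p)\times\GL_3(\Q_p)$. Let $K_p$ be the upper triangular Iwahori subgroup. Let $t,m\in G_p$ have components
$$t_v=\big(\mathrm{diag}(p^2,p),\mathrm{diag}(p^2,p,1)\big),\qquad
m_v=\left(1,\left(\begin{smallmatrix}0&1&1\\1&0&1\\0&0&1\end{smallmatrix}\right)\right).$$
For $r\ge1$, put $C_r=H_p\cap mt^rK_pt^{-r}m^{-1}$. Its components consist of the matrices $\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\equiv1\pmod{p^r}$ with $c+d\equiv1\pmod{p^{2r}}$.

Ordinarity means that $[K_ptK_p]$ has eigenvectors $\varphi\in\pi_p^{K_p}$ and $\wt\varphi\in\wt\pi_p^{K_p}$, with eigenvalues $\alpha,\wt\alpha$ such that $\alpha^{-1}t^{-1}$ is power-bounded on $W$ and $\wt\alpha^{-1}t^{-1}$ is power-bounded on $\wt W$. Put
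$$\psi_r=\alpha^{-r}\vol(C_r)^{-1}1_{mt^rK_p},\qquad \wt\psi_r=\wt\alpha^{-r}\vol(C_r)^{-1}1_{mt^rK_p}.$$

Let $\Gamma=1+p\Z_p$ and $\Gamma_r=\Gamma/(1+p^r\Z_p)$. We regard a character $\chi$ of $\Gamma_r$ as a Hecke character of $E$ through the norm to $\Q$. Let $\zeta(\chi)$ be the product of the central Rankin--Selberg integrals of $\pi_p(\psi_r)\varphi$ and $\wt\pi_p(\wt\psi_r)\wt\varphi$, both twisted by $\chi$.

The following facts are known \cite{Jan,LS}; see also \cite[\S1.1]{DZ}. The number $\zeta(\chi)$ is independent of $r$. It is nonzero for $\chi=1$, because $\Pi_p$ is unramified and tempered. Finally, there is a bounded measure $\mu_\Pi$ on $\Gamma$ such that, up to a nonzero constant,
$$\int_\Gamma\chi\,d\mu_\Pi=\zeta(\chi)\,L^{(p)}(1/2,\Pi\otimes\chi).$$
Its total mass is $0$ by Assumption \ref{asmp}(2). We put $\cL_p'(\Pi)=\int_\Gamma\log_p\,d\mu_\Pi$.

\section{Relative trace formula and proof of the main theorem}\label{s3}

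\subsection{Test functions}\label{test}
Let $G'=\mathrm{Res}_{E/F}(\GL_2\times\GL_3)$, with the subgroups $\mathrm{Res}_{E/F}\GL_2$ and $\GL_{2,F}\times\GL_{3,F}$. Write $O(\gamma,f',\chi)$ and $I_\Pi(f',\chi)$ for the Jacquet--Rallis orbital integral and relative character, twisted by $\chi\circ\det$ on the first subgroup. Transfer factors are included in the local orbital integrals.

Let $\Theta_v$ be the relative character of $\pi_v$ formed from the functionals in (A1). We say that $f'_v$ is a transfer of $f_v$ if it matches $f_v$ on $G_v$ and matches $0$ on the other unitary groups. In that case, by \cite{Beu2},
\begin{equation}\label{char}
I_{\Pi_v}(f'_v,1)=c_v\Theta_v(f_v)\quad\text{with }c_v\ne0 .
\end{equation}
At a split place, $G'_v=G_v\times G_v$, and we take $f_{1,v}\otimes f_{2,v}$ as the transfer of $f_{1,v}*f_{2,v}^\vee$.

\subsubsection{Bad places}
Let $v\in S$ with $v\nmid p$. The distribution $\Theta_v$ is nonzero on the regular locus \cite[Theorem A.2]{Zha14}. So we can choose a small principal congruence subgroup $K_v$ and an element $g_v$ such that $K_vg_v$ is regular and $\Theta_v(1_{K_vg_v})\neq0$. This fixes $K$. Put $f_{1,v}=1_{K_v}$ and $f_{2,v}=1_{g_v^{-1}K_v}$.

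For nonsplit $v$, choose a transfer $f'_v$ of $f_{1,v}*f_{2,v}^\vee$ supported on the regular orbits that match $G_v$. This is possible because, on the regular locus, the map to the orbit space is a submersion whose fibers are single orbits.

\subsubsection{The prime $p$}
Choose $e_p$ in the Iwahori--Hecke algebra that acts on $\pi_p^{K_p}$ as the rank one operator $\varphi\otimes\wt\varphi$. Put $f_{1,p}=\psi_r*e_p$ and $f_{2,p}=\wt\psi_r$. Then $I_{\Pi_p}(f'_p,\chi)$ is a fixed nonzero multiple of $\zeta(\chi)$. These are the only components that depend on $r$.

\subsubsection{Archimedean places}
The function $P_W(g)=\langle w,g\wt w\rangle$ is a regular function on the categorical double quotient, which is common to the unitary groups and $G'$. The constant function $1$ on the compact group has a Schwartz transfer \cite[\S4]{BLZZ}; see also \cite{MSY}. Multiplying it by $P_W$, we get a transfer $f'_\infty$ of $P_W$. By Schur orthogonality, $\Theta_\infty(P_W)\ne0$.

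\subsubsection{Good places}
By \cite[\S\S3--4]{BLZZ}, there is a multiplier that acts as the identity on $\Pi$ and kills the rest of the automorphic spectrum of $G'$ at our level. It is a finite sum of tensor products of archimedean multipliers and Hecke operators at split places outside $S$. The archimedean multipliers are compatible with transfer. As $P_W$ has a single infinitesimal character, they multiply the orbital integrals of $f'_\infty$ by scalars.

So, on orbital integrals, the multiplier has the same effect as a Hecke operator $T'$ of $G'$ at split places outside $S$. Let $T_1\in\T-\m$ be the operator matching $T'$. With the $T_v$ from Theorem \ref{local}, put
$$f_1^S=T_0,\qquad f_2^S=\Big(T_0T_1\prod_{v\in S\text{ nonsplit}}T_v\Big)^\vee .$$
Let $f=f_1*f_2^\vee$. Let $f'$ be the transfer of $f\otimes P_W$ obtained from the above choices, with $T'$ as the transfer of $T_1$. At inert places outside $S$, it is the unit, by the fundamental lemma \cite{Yun,Beu3}. Put $Z_1=Z(f_1)$ and $Z_2=\wt Z(f_2)$. Their supports are disjoint by regularity \cite[\S8]{RSZ}.

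By the definition of $z_\Pi$ and $\wt z_\Pi$, the height $h(Z_1,Z_2)$ is a nonzero constant times
$$h(z_\Pi,\wt z_\Pi)\,\pi(f^S)\prod_{v\in S}\Theta_v(f_v).$$
The factor at $p$ is a fixed nonzero multiple of $\zeta(1)$. Hence
\begin{equation}\label{hside}
h(Z_1,Z_2)=c_1\,h(z_\Pi,\wt z_\Pi)
\end{equation}
with $c_1\ne0$ independent of $r$.

\subsection{The analytic side}
For an inert $v\notin S$, the integral $O(\gamma,f'_v,\chi)$ is an element of $\Z[\Gamma]$ evaluated at $\chi$. Let $\partial O(\gamma,f'_v)$ be its image under $\sigma\mapsto\log_p\sigma$. Put
$$\partial I_v=\sum_\gamma \partial O(\gamma,f'_v)\,O(\gamma,f'^v,1),$$
where $\gamma$ runs over the regular orbits matching $G^{(v)}(F)$.

\begin{prop}\label{an}
There is $c_2\ne0$ such that
$$\lim_{r\to\infty}\ \sum_{v\notin S\ \mathrm{inert}}\partial I_v=c_2\,\cL'_p(\Pi).$$
\end{prop}

\begin{proof}
By regular support and the choice of the multiplier, the relative trace formula reads
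\begin{equation}\label{rtf}
\sum_\gamma O(\gamma,f',\chi)=I_\Pi(f',\chi)
\end{equation}
for every character $\chi$ of $\Gamma_r$. The sum is finite, since the contributing rational orbits lie in a compact adelic subset of the categorical quotient.

Factor $I_\Pi$ into local characters. Away from $p$, the normalized local zeta integrals are Laurent polynomials in values of $\chi$. So the right side of \eqref{rtf} is $\chi(R\mu_\Pi)$, where $R\in L[\Gamma]$ is independent of $r$. By \eqref{char}, $R$ is nonzero at the trivial character.

We claim that each term on the left comes from an element $\nu_\gamma\in p^{-c}\cO[\Gamma_r]$, with $c$ independent of $\gamma$ and $r$. At finite places away from $p$, the test functions are fixed and are bi-invariant under open compact subgroups. This bounds their denominators. The factor at $p$ is
$$\int_{H_p\times H_p}f_p(h_1^{-1}gh_2)\,\chi(\det h_1h_2)\,dh_1dh_2,$$
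where $g$ matches $\gamma$. As $f_p$ is bi-$C_r$-invariant, this comes from $(\alpha\wt\alpha)^{-r}p^{-c}\cO[\Gamma_r]$. It vanishes unless $g\in H_pmt^rbt^{-r}m^{-1}H_p$ for some $b\in\mathrm{supp}(e_p)$. In that case the archimedean factor is $0$ or a fixed multiple of
$$P_W(\gamma)=\langle t^{-r}m^{-1}w,\ b\,t^{-r}m^{-1}\wt w\rangle .$$
Here we evaluate $P_W$ at $p$, which is allowed because the orbit is rational. By ordinarity, this value lies in $(\alpha\wt\alpha)^rp^{-c}\cO$. The claim follows.

Thus $\sum_\gamma\nu_\gamma=R\mu_\Pi$ in $p^{-c}\cO[\Gamma_r]$. Apply the map $D$ induced by $\log_p$, which is defined modulo $p^{r-c}$. It satisfies the Leibniz rule with respect to the augmentation. Since $\mu_\Pi$ has mass $0$, the right side gives $R(1)\cL_p'(\Pi)$.

Suppose $\nu_\gamma\ne0$. By our choices, $\gamma$ matches $G_v$ at all archimedean places and at all places of $S$. By incoherence, it fails to match at some inert $v\notin S$. At each such place the local factor has augmentation $0$. So $D\nu_\gamma$ vanishes unless there is exactly one such place $v$, and then it is the corresponding term of $\partial I_v$.
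\end{proof}

\subsection{Local comparison}

\begin{prop}\label{good}
Let $v\notin S$. Then $\sum_{u\mid v}h_u(Z_1,Z_2)$ equals $0$ if $v$ is split, and $c_3\,\partial I_v$ if $v$ is inert. Here $c_3\ne0$ is independent of $v$ and $r$.
\end{prop}

\begin{proof}
We may compute on the smooth PEL models of \cite{RSZ}, dividing by the degree of the base extension. Let $\mathcal Z_i$ be the integral models of the cycles.

By (A2) and the choice of $T_0$, the class of $\mathcal Z_1$ on the local model is zero. So in \eqref{eta} we can take $\eta$ to be defined on the complement of $|\mathcal Z_1|$ in the model. The valuation of $\int_{Z_2}\eta$ is then, up to sign, the degree of the cup product of the two classes with supports. On each connected component of the intersection of two underlying cycles, this degree is the usual intersection number multiplied by the pairing of the two coefficient sections.

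The intersection is described in \cite[\S3]{Zha12} and \cite[\S8]{RSZ}. It is empty for split $v$. For inert $v$, it is supported on the basic locus and decomposes according to the regular orbits of $g\in G^{(v)}(F)$. The part indexed by $g$ has intersection number $O(g,f^v)\,\mathrm{Int}_v(g)$, up to a constant depending only on measures. Here $\mathrm{Int}_v(g)$ is the intersection number on the Rapoport--Zink space.

Under the uniformization, $\cW$ is the local system attached to the representation $W$ of $G^{(v)}(F)$. So on this part the coefficient sections pair to $P_W(g)$.

Finally, the arithmetic fundamental lemma \cite{Zha21,MZ,ZZ} holds at every odd unramified inert place. It says that $\partial O(\gamma,f'_v)$ is a universal nonzero multiple of $\mathrm{Int}_v(g)\log_p\mathrm N(v)$ when $\gamma$ matches $g$. Summing over $g$ gives the result.
\end{proof}

\begin{prop}\label{split}
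If $u$ lies above a split place of $S$, then $h_u(Z_1,Z_2)\to0$ as $r\to\infty$.
\end{prop}

\begin{proof}
Let $E^1$ be the torus of norm one elements. Let $E_r/E$ be the abelian extension attached, by $s\mapsto s/\bar s$, to the level subgroup of $E^1$ that is maximal away from $p$ and is $1+p^r\Z_p$ at each place above $p$. Since $\det C_r\equiv1\pmod{p^r}$, each curve in $Z_2$ maps to $\mathrm{Spec}\,E_r$. So $Z_2$ is the trace of a cycle over $E_r$ in the image of $T_0$. By ordinarity, this cycle and $Z_1$ have denominators bounded independently of $r$.

We claim that the local extension of $E_u$ cut out by $\bigcup_rE_r$ contains the cyclotomic $\Z_p$-extension $k_\infty$ of $E_u$. Let $\beta\in E$ generate a power of $u$. Then $\beta/\bar\beta$ is not a root of unity.

If $u\nmid p$, it follows that Frobenius has infinite order, which proves the claim. If $u\mid p$, inertia gives a rank one subgroup supported at the place of $F$ below $u$. Since $F\neq\Q$, there is another place above $p$, and there $\beta/\bar\beta$ is a unit of infinite order. So the decomposition group has rank two. As $E_u=\Q_p$, the local extension contains every $\Z_p$-extension of $E_u$.

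Let $k_j\subset k_\infty$ be the layer of degree $p^j$. For large $r$, we can write $Z_2=\mathrm{Tr}_{k_j/E_u}Z'$, where $Z'$ has bounded denominators. Then
$$h_u(Z_1,Z_2)=\log_u\mathrm{Nm}_{k_j/E_u}\,\kappa_{k_j}(Z_1,Z').$$
The denominators of $\kappa_{k_j}(Z_1,Z')$ are bounded independently of $j$ and $r$. Indeed, after a fixed scaling, the mixed extension has a lattice with fixed graded pieces. The splitting for $Z_1$ can be made over $E_u$, so it is controlled by the torsion in one finitely generated cohomology group. The splitting for $Z'$ is needed only for $u\mid p$. It is controlled by the invariants over $k_\infty$ of $(V^+)^*(1)$ modulo a lattice. This group is finite, since a crystalline character of odd Frobenius weight is nontrivial over $k_\infty$.

Since $\log_u\mathrm{Nm}(k_j^\times)\subset p^j\Z_p$, the proposition follows.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
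The nonsplit places of $S$ contribute $0$ to $h(Z_1,Z_2)$, by Theorem \ref{local}. Let $r\to\infty$. Then \eqref{hside} and Propositions \ref{an}, \ref{good} and \ref{split} give
$$c_1\,h(z_\Pi,\wt z_\Pi)=c_2c_3\,\cL'_p(\Pi),\qquad c_1c_2c_3\ne0 .$$
This proves the theorem. \qed

\section{Hodge--Tate periods and local heights}\label{s4}

Fix a nonsplit $v\in S$, of residue characteristic $\ell\ne p$. Let $\varpi$ be a uniformizer of $E_v$, and let $q$ be the cardinality of its residue field. Let $k$ be a sufficiently large finite extension of $E_v$. Topological terms refer to Berkovich spaces. The level $K^v$ is fixed, and a subscript $\infty$ now means infinite level at $v$. We write $\Lambda$ for a finite quotient of $\cO$.

\subsection{The period map}\label{geo}
Let $n\in\{2,3\}$ and $d=n-1$. Let $\PP_n$ be the space of lines in $\V_{n,v}\otimes_{E_v}k$.

If $\V_{n,v}$ is isotropic, fix two distinct isotropic $E_v$-lines $x,y$. Let $P=MN$ be the stabilizer of $x$, where the torus $M$ also stabilizes $y$. Let $a\in M$ act by $\varpi^{-1}$ on $x$, by $\bar\varpi$ on $y$, and trivially on their orthogonal complement. Conjugation by $a$ multiplies the Haar measure of $N$ by $q^d$. If $\V_{2,v}$ is isotropic, we use the same $x,y,a$ for both values of $n$.

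We use the following known facts. For (G1)--(G3), see \cite{Sch,CS,RZ,SW}. In the presence of ramification, they follow from the description of the Shimura variety as a fiber product of the flag variety and the Igusa stack \cite{DHKZ}.

\begin{itemize}
\item[(G1)] There is a map $\HT:X_{n,\infty}\to\PP_n$ with $\HT(zg)=g^{-1}\HT(z)$. It is invariant under Hecke operators away from $v$, and compatible with $X_2\to X_3$. The preimage of a compact analytic domain descends to a compact analytic domain at finite level.

\item[(G2)] The basic locus $\PP_n^b$ is the complement of the set of isotropic $E_v$-lines. Let $\U_n^{(v)}$ be the corresponding factor of $G^{(v)}$, and put $J_n=\U_n^{(v)}(F_v)$. The Rapoport--Zink space $\cM_n$ of infinite level is a $J_n$-torsor over $\PP^b_n$. Compatibly with $X_2\to X_3$,
$$\HT^{-1}(\PP_n^b)=\cM_n\times^{J_n}\big(\U_n^{(v)}(F)\backslash\U_n^{(v)}(\A^\infty)/K_n^v\big).$$
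Put $\cF=R\pi_{\mathrm{HT}*}(\cW_n\otimes\Lambda)$. On $\PP_n^b$, it is therefore the sheaf attached to the smooth $J_n$-module $\cA_n\otimes\Lambda$, where $\cA_n$ is the module of integral $W_n$-valued automorphic forms.

\item[(G3)] The geometric stalk $\cF_x$ is the cohomology of the $\mu$-ordinary Igusa tower with coefficients in $\cW_n\otimes\Lambda$. Up to perfection, this is a tower of smooth varieties of dimension $d$. The group $N$ acts trivially. Right translation by $a$ is, up to a scalar, the quotient by the canonical subgroup. So at each finite level, some power $a^j$ acts as the geometric $q^j$-Frobenius.

\item[(G4)] Compact analytic domains have finite cohomology with coefficients in $\Lambda$. At finite level, the nonbasic locus is such a domain, and it has a cofinal system of neighborhoods with the same cohomology as itself \cite{Hub}.
\end{itemize}

The local system $\cW_n$ has weight $0$. So (G3) and Deligne's theorem \cite{Del} give
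\begin{equation}\label{del}
|c|\ge q^{i/2}\quad\text{for every eigenvalue $c$ of $a$ on }H^i(\mathrm{Ig}_n,\cW_n).
\end{equation}
The same bound holds for $a^{-1}$ at the point $y$, and for the dual coefficients.

\subsection{Weights of Igusa varieties}\label{igusa}
On the $\m$-part, the bound \eqref{del} improves in low degrees.

\begin{prop}\label{weights}
For every $i$, every eigenvalue $c$ of $a$ on $H^i(\mathrm{Ig}_n,\cW_n)_\m$ satisfies $|c|\ge q^{d/2}$.
\end{prop}

\begin{proof}
In this proof cohomology is geometric. Let $K'$ be a small pro-$\ell$ subgroup with an Iwahori factorization, and put $M_0=K'\cap M$. Let $U$ be the operator $a^{-1}$ followed by averaging over $K'$. For a smooth representation $\sigma$ over $\Lambda$, Jacquet's lemma gives
\begin{equation}\label{jac}
\sigma_N^{M_0}=\sigma^{K'}[U^{-1}],
\end{equation}
where $U$ corresponds to $a^{-1}$. Jacquet modules are unnormalized.

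For a $P$-stable locally closed subset $C\subset\PP_n$, put
$$\sJ^i(C)=\Big(\varprojlim_\Lambda H_c^i(C,\cF)_N^{M_0}\Big)\otimes L .$$
We use the cells $\{x\}$, $C_1=\PP(x^\perp)-\{x\}$ and $C_2=\PP_n-\PP(x^\perp)$. The cell $C_1$ is empty if $n=2$. The computations below show that the groups in the inverse limit are finite. So the long exact sequences of the stratification hold for $\sJ$.

\emph{The whole space and the point.} By \eqref{jac}, $\sJ^i(\PP_n)$ is a summand of the cohomology of $X_n$ at level $K'$. So (A2) gives $\sJ^i(\PP_n)_\m=0$ for $i<d$. By (G3), we have $\sJ^i(\{x\})=H^i(\mathrm{Ig}_n,\cW_n)^{M_0}$.

\emph{The open cell.} The element $a^{-1}$ contracts the affine space $C_2$ to $y$. Let $D$ be a $K'$-stable open polydisc around $y$. Then
$$H^i_c(C_2,\cF)_N^{M_0}=H^i_c(D,\cF)^{K'}[U^{-1}].$$
To see surjectivity, note that a high power of $a^{-1}$ moves any class into $D$ and makes it invariant under the opposite unipotent part of $K'$. To see injectivity, note that a class which dies in the coinvariants is killed on $a^jD$ by averaging over $a^j(K'\cap N)a^{-j}$, for large $j$. It is then killed by $U^j$.

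The operator $U$ has finite image, since it factors through the cohomology of a compact subdomain. Its transpose under Poincar\'e duality is $a$ followed by averaging. The $j$-th power of the transpose factors through restriction to $K'a^{-j}D$, and these sets shrink to $K'y$. So the part on which the transpose is invertible is the $M_0$-invariant part of the stalk at $y$, in degree $2d-i$ and with dual coefficients. There the transpose acts as $a$.

Hence the eigenvalues of $a$ on $\sJ^i(C_2)$ are the eigenvalues of $a^{-1}$ on this stalk. By \eqref{del}, their absolute values are at least $q^{(2d-i)/2}$. For $i\le d$, they are therefore at least $q^{d/2}$.

\emph{The middle cell.} Let $n=3$. Then $C_1$ is an affine line in $\PP_3^b$. The space $\cM_3$ classifies modifications from the trivial unitary bundle on the Fargues--Fontaine curve to the basic one. Over $C_1$, the modification preserves the flag $x\subset x^\perp$ and is trivial on $x$. So it carries $x$ to an isotropic line of the nearby hermitian space.

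Fix such a line, with stabilizer $P'=M'N'\subset J_3$. Fix also the induced modification on the graded pieces; this identifies $M$ with $M'$. The resulting subspace $\cM_P\subset\cM_3$ is an $N'$-torsor over $C_1$. Exchanging the two bundles, we see that it is also an $N$-torsor over the corresponding affine line for $P'$.

Now take coinvariants of $R\Gamma_c(\cM_P,\Lambda)\otimes\cA_3$ under $N\times N'$, in either order. The modulus characters of $N$ and $N'$ agree, so we obtain an $M$-equivariant isomorphism
$$R\Gamma_c(C_1,\cF)_N\simeq(\cA_3\otimes\Lambda)_{N'}(-1)[-2].$$
By \eqref{jac}, the eigenvalues of $a$ on $\sJ^*(C_1)_\m$ are exponents of the Jacquet module of $(\cA_3\otimes L)_\m$. By (A3) and Casselman's criterion, their absolute values are at least $q^{d/2}$.

\emph{Conclusion.} Suppose $|c|<q^{d/2}$. Then $i<d$ by \eqref{del}. So $\sJ^i(\{x\})_\m$ injects into $\sJ^{i+1}(C_1\cup C_2)_\m$. Thus $c$ occurs in $\sJ^{i+1}(C_1)_\m$ or in $\sJ^{i+1}(C_2)_\m$. As $i+1\le d$, both cases have been excluded.
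\end{proof}

\subsection{The functional defined by the diagonal}
We now work on $\PP_2\times\PP_3$, with $J=J_2\times J_3$ and $\cA=\cA_2\otimes\cA_3$. Let $\Delta\simeq\PP_2$ be the diagonal. It contains the periods of $Y_\infty g^v$ for every $g^v\in G^v$.

For a compact analytic domain $\Omega$ stable under $K'\subset G_v$, let $X(\Omega,K')$ be its preimage at level $K'K^v$, as a space over $k$. For a closed subset $C$, put
$$\sH^i(C)=\varinjlim_{\Omega,K'}H^i\big(X(\Omega,K'),\cW(2)\big),$$
where $\Omega$ runs over the neighborhoods of $C$. This is absolute cohomology with coefficients in $L$. Each term is a finite-dimensional $\T$-module, so taking $\m$-parts is exact. The stabilizer of $C$ acts smoothly on $\sH^i(C)$.

Fix $g^v\in G^v$. Restrict a class to $Yg^v$ at a small level, pair it with the coefficient section, take the trace, and multiply by the volume of the level. This defines
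$$\tau:\sH^3(\Delta)\longrightarrow H^1(k,L(1)).$$
The map $\tau$ is $H_v$-invariant, because $H_v$ is unimodular.

\begin{prop}\label{van}
The map $\tau$ vanishes on $\sH^3(\Delta)_\m$.
\end{prop}

\begin{proof}
Let $\Delta^{nb}$ be the set of isotropic $E_v$-lines in $\Delta$. By (G2), its complement in $\Delta$ lies in $\PP_2^b\times\PP_3^b$.

\emph{Step 1.} Let $\xi\in\sH^3(\Delta)_\m$ have image $0$ in $\sH^3(\Delta^{nb})$. We show that $\tau(\xi)=0$.

Represent $\xi$ on $X(\Omega,K')$, with $K'$ pro-$\ell$, so that it vanishes over a compact analytic neighborhood $\Omega'\subset\Omega$ of $\Delta^{nb}$. After shrinking $\Omega$, we may assume that the closure of $\Omega-\Omega'$ is in the basic locus. Then $\xi$ lifts to the $\m$-part of the finite-dimensional space
$$Q=H^3\big(X(\Omega,K'),X(\Omega',K');\cW(2)\big).$$
By (G2), the relative cohomology with coefficients in $\Lambda$ is
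\begin{equation}\label{rel}
H_c^*\big(\Omega-\Omega',\underline{\cA\otimes\Lambda}(2)\big)^{K'},
\end{equation}
where the underline denotes the sheaf attached to a $J$-module.

Let $\mathcal P:\cA\to\cO$ be the period integral over $H^{(v)}(F)\backslash H^{(v)}(\A^\infty)$, translated by $g^v$, paired with the coefficient section, and scaled to be integral. By (G2), the basic locus of $Y_\infty$ is a finite union of quotients $\Gamma_i\backslash\cM_2$. Its trace map is the trace map of $\cM_2$ combined with integration over $\Gamma_i\backslash J_2$. So, up to a constant, $\tau$ is computed on \eqref{rel} by first restricting to $\Delta$ and applying the map of sheaves induced by $\mathcal P$.

The functional $\mathcal P$ is invariant under the diagonal $J_2$, and the nearby pair differs from $(\V_{2,v},\V_{3,v})$. So (A1), applied to contragredients, and (A3) show that $\mathcal P$ vanishes on $(\cA\otimes L)_\m$.

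Let $\cA=\bigoplus_s\cA_s$ be the decomposition by depth, which is defined over $\cO$ \cite[Appendix]{Dat}. Each $\cA_s$ is generated by its vectors fixed under one open compact subgroup. When $\Lambda$ is the residue field, \eqref{rel} is finite, so only finitely many $s$ contribute. By d\'evissage, the other $s$ contribute nothing for any $\Lambda$.

By admissibility, there is an integral $T\in\T-\m$ that maps these finitely many $\cA_s$ into $(\cA\otimes L)_\m$. Then $\mathcal P\circ T$ vanishes on them. Passing to the limit over $\Lambda$, we get $\tau\circ T=0$ on $Q$. Since $T$ is invertible on $Q_\m$, we have $\tau(\xi)=0$.

\emph{Step 2.} If $\V_{2,v}$ is anisotropic, then $\Delta^{nb}$ is empty and we are done. Otherwise $\Delta^{nb}=H_v/P$, where $P\subset H_v$ is the stabilizer of $x$. Then
$$\sH^3(\Delta^{nb})_\m=\mathrm{Ind}_P^{H_v}\sigma,\qquad \sigma=\sH^3(\{(x,x)\})_\m,$$
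with unnormalized induction.

By (G3), (G4) and the K\"unneth formula, $\sigma$ is built from subquotients of the Galois cohomology of
$$H^*(\mathrm{Ig}_2,\cW_2)_\m\otimes H^*(\mathrm{Ig}_3,\cW_3)_\m(2).$$
So $N$ acts trivially on $\sigma$, and $a$ acts locally finitely. By Proposition \ref{weights}, its eigenvalues $c$ satisfy
$$|c|\ge q^{1/2}\cdot q=q^{3/2}.$$

By the geometric lemma, the eigenvalues of $a$ on the Jacquet module of $\mathrm{Ind}_P^{H_v}\sigma$ have absolute values $|c|$ and $q/|c|$. Neither equals $1$. So the trivial representation is not a subquotient of $\mathrm{Ind}_P^{H_v}\sigma$.

By Step 1, the restriction of $\tau$ to $\sH^3(\Delta)_\m$ factors through a subrepresentation of $\mathrm{Ind}_P^{H_v}\sigma$. As it is $H_v$-invariant, it is zero.
\end{proof}

\subsection{Proof of Theorem \ref{local}}
Let $g'=(g_2,g_3)\in G_v$ be regular. Then $g'\Delta\cap\Delta=\emptyset$. Indeed, a common point gives an eigenline of $g_2^{-1}g_3$ contained in $e^\perp$, over some field extension. But regularity implies that the translates of the linear form $(\cdot,e)$ under the powers of $g_2^{-1}g_3$ span the dual space.

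So the compact sets $K_v\Delta$ and $K_vg\Delta$ are disjoint. Choose a $K_v$-stable compact analytic neighborhood $\Omega$ of $K_vg\Delta$ that does not meet $K_v\Delta$. The $\T$-module
$$B=H^3\big(X(\Omega,K_v),\cW(2)\big)$$
is finite-dimensional. Choose $T_v\in\T-\m$ with $T_vB\subset B_\m$. This choice does not involve $f_1^v$ or $f_2^v$.

Put $Z_1=T_0Z(1_{K_v}\otimes f_1^v)$ and $Z_2=T_0\wt Z(1_{g^{-1}K_v}\otimes f_2^v)$. By (G1), the domain $X(\Omega,K_v)$ contains $|Z_2|$ and does not meet $|Z_1|$. So the class $\eta$ in \eqref{eta} restricts to an element $\eta_\Omega\in B$, and
$$\kappa_k(Z_1,T_vZ_2)=\int_{Z_2}T_v\eta_\Omega .$$
The right side is a linear combination, over finitely many $g^v$, of the values of $\tau$ on $g^{-1}T_v\eta_\Omega\in\sH^3(\Delta)_\m$. It vanishes by Proposition \ref{van}. Since $H^1(E_v,L(1))\to H^1(k,L(1))$ is injective, the theorem follows. \qed

\end{document}
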